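\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\Pf}[1]{\noindent{\bf Proof#1} --- \hspace{2mm}}
\newcommand{\EndPf}{$\;\;\Box$\par\vspace{4mm}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\title{Isotropic Autonomous Multiple Integrals\\
with Borel Nonconvex Integrands:\\
Lipschitz Regularity of Minimizers\\
and DuBois-Reymond Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider scalar local minimizers of $\int L(u,|\nabla u|)\,dx$ in any
number of variables, with $L$ only a Borel function. We show that they are
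locally Lipschitz as soon as $L$ has growth of order $p>1$. No convexity,
ellipticity, or continuity is required. For bounded minimizers the order of
growth may also vary, in a merely measurable way, with the value of $u$.
The proof removes the nonconvexity by a reparametrization, and bounds the
DuBois-Reymond function by following its large values along straight rays.
\end{abstract}

\section{Introduction}

Our subject is the interior regularity of the scalar local minimizers of
\begin{equation}\label{F}
{\cal L}(u,\Omega):=\int_\Omega L(u(x),|\nabla u(x)|)\,dx ,
\end{equation}
where $\Omega\subset\R^n$ is open, $n\ge2$, and
$L\colon\R\times\R_+\to\R_+$ is a Borel function. Only the size of $L$ is
restricted: for some constants $1<p\le q$, $\Lambda\ge1$, and $\omega>1$,
\begin{eqnarray}
&\forall\,(s,t)\in\R\times\R_+,\quad
\Lambda^{-1}t^p-\Lambda\le L(s,t)\le\Lambda(1+t^q),\label{gr}\\
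&\forall\,(s,t)\in\R\times\R_+,\quad
L(s,\omega t)\ge 2\omega L(s,t)-\Lambda .\label{nab}
\end{eqnarray}
The ratio $q/p$ is arbitrary. Inequality (\ref{nab}) is the $\nabla_2$
condition of the theory of Orlicz spaces. When $p=q$ it follows from
(\ref{gr}), with a larger $\Lambda$. A typical example is
\begin{equation}\label{ex}
L(s,t)=a(s,t)\,t^{p(s)}+b(s,t),
\end{equation}
with $a$, $b$, $p$ bounded Borel functions, $\inf a>0$, $b\ge0$, and
$\inf p>1$.

For one independent variable, autonomy and superlinear growth force
minimizers to be Lipschitz. After the work of Clarke and Vinter \cite{CV}
and of Ambrosio, Ascenzi, and Buttazzo \cite{AAB} on Lagrangians convex in
the velocity, this was established for locally bounded Borel Lagrangians by
Dal Maso and Frankowska \cite{DMF}. They compare a minimizer with its
reparametrizations, note that by the Lyapunov theorem this problem can be
convexified at no cost, and read the bound on the velocity from the
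DuBois-Reymond constant of the convexified problem.

For multiple integrals, what is known under growth conditions alone is
H\"older continuity, proved for $p=q$ by Giaquinta and Giusti \cite{GG}.
Gradient bounds have been obtained in two directions. In the first one the
integrand may be nonconvex or degenerate for bounded gradients, but it is
elliptic for large gradients and regular in $u$ (see, e.g.,
\cite{CE,FFM,EPT}). In the second one the integrand jumps across one level
of $u$, and is elliptic on both sides. The two-phase Bernoulli problem was
treated by Alt, Caffarelli, and Friedman \cite{ACF}, and its version for the
$p$-Laplacian by Dipierro and Karakhanyan \cite{DK}. The case of
$|\nabla u^+|^p+|\nabla u^-|^q$, left open by Colombo, Kim, and Shahgholian
\cite{CKS}, has just been settled in \cite{T}, which is the result closest
to ours. These three two-phase functionals have the form (\ref{ex}). As far
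as we know, it has remained open whether ellipticity and regularity in $u$
can be dispensed with altogether in every dimension, as they can for $n=1$.

In Section~\ref{main} we answer this question for the functionals (\ref{F}).
If (\ref{gr}) holds with $p=q$, all local minimizers are locally Lipschitz
(Theorem~\ref{T1}). Under (\ref{gr}) and (\ref{nab}) the same is true of all
locally bounded ones (Theorem~\ref{T2}).

The first step is the argument of \cite{DMF}, applied to competitors which
locally depend on one variable. By choosing the speed at which each level
is crossed we convexify $L$ (Lemmas~\ref{cross} and~\ref{relax}). The
minimizer is then a limit of smooth solutions $v$ of regular problems, with
integrands $F(s,t)$. As in \cite{DMF}, it remains to bound the
DuBois-Reymond function
$$P:=|\nabla v|\,F_t(v,|\nabla v|)-F(v,|\nabla v|),$$
and this must be done with no control on $F_s$ and $F_{tt}$.

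For $n\ge2$ the function $P$ is not constant. In Section~\ref{DuB} we show
that it satisfies an integral inequality in which $F_s$ and $F_{tt}$ do not
appear (Lemma~\ref{cacc}). This inequality controls the derivative of $P$
only in the direction of $\nabla v$, so De Giorgi's iteration does not apply.
We measure the levels of $v$ by the time $\psi_k$ which a one-dimensional
extremal with constant $k$ takes to reach them. If $\{P>k\}$ is small, then
$\psi_k(v)$ is close to a $1$-Lipschitz function, and large values of $P$ can
travel only along the segments where the slope of this function is
almost~$1$ (Lemma~\ref{tube}).

In Section~\ref{rays} we start from a very small set where $P$ is large and
follow these segments to larger and larger such sets (Lemma~\ref{step}).
The segments turn out to be almost aligned, so the process cannot leave the
domain (Lemma~\ref{chain}). This contradicts an integral bound on $P$.

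The use of $P$ for smooth equations goes back to Payne and Philippin
\cite{PP} and to Modica \cite{Mo}, and such functions appear also in
\cite{T}. The geometry of the rays of a $1$-Lipschitz function is borrowed
from optimal transport \cite{EG}, and the weighted estimate in
Lemma~\ref{tube} is of Agmon type \cite{Ag}. Our hypotheses are stronger
than those of \cite{DMF}: the proof uses the isotropy of $L$, the polynomial
bounds, and (\ref{nab}).

\section{Lipschitz Regularity of Minimizers}\label{main}

We write $B(x,r)$ for open balls and $B_r:=B(0,r)$. A function
$u\in W^{1,1}_{loc}(\Omega)$ is a {\em local minimizer\/} if, for every ball
$B\subset\subset\Omega$, we have ${\cal L}(u,B)<+\infty$ and
${\cal L}(u,B)\le{\cal L}(z,B)$ for all $z\in u+W^{1,1}_0(B)$.

\begin{Theorem}\label{T1}
Let $L\colon\R\times\R_+\to\R_+$ be a Borel function satisfying (\ref{gr})
with $p=q$. Then every local minimizer $u$ is locally Lipschitz, and for
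$B(x_0,R)\subset\subset\Omega$
$$\|\nabla u\|_{L^\infty(B(x_0,R/4))}\le
C(n,p,\Lambda)\Big(1+\frac1R\osc_{B(x_0,R)}u\Big).$$
\end{Theorem}

This will be deduced from the following statement.

\begin{Theorem}\label{T2}
Let $L\colon\R\times\R_+\to\R_+$ be a Borel function satisfying (\ref{gr})
and (\ref{nab}), and let $u$ be a local minimizer whose essential oscillation
on $B(x_0,R)\subset\subset\Omega$ is at most $MR$. Then $|\nabla u|\le K$
a.e.\ in $B(x_0,R/4)$, where $K=K(n,p,q,\Lambda,\omega,M)$.
\end{Theorem}

\begin{Remark}{\rm
Lipschitz continuity is optimal. If $L=a(s)^2t^2$, with $1\le a\le2$ Borel,
and $\Psi$ is a primitive of $a$, then $\Psi^{-1}(x_1)$ is a local minimizer.
Autonomy cannot be dropped, since the minimizers of $\int a(x)|\nabla u|^2dx$
are in general only H\"older continuous \cite{PS}.}
\end{Remark}

The proof rests on an estimate for smooth solutions. Let
$F\colon\R\times(0,+\infty)\to\R_+$ be smooth, with $F_t>0$ and $F_{tt}>0$,
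and let $P:=tF_t-F$. Assume that $P(s,t)\to+\infty$ as $t\to+\infty$ and
that, for some $A\ge1$,
\begin{equation}\label{S}
P\ge A\quad\Longrightarrow\quad tF_t\le AP\quad\&\quad
A^{-1}P^{1/q}\le t\le AP .
\end{equation}
Let $v,f\in C^\infty(B_1)$ satisfy $|v|\le M$, $|f|\le M$, and
\begin{equation}\label{EL}
\dv\Big(F_t(v,|\nabla v|)\frac{\nabla v}{|\nabla v|}\Big)-F_s(v,|\nabla v|)=f
\quad\mbox{on }\{\nabla v\ne0\}.
\end{equation}

\begin{Proposition}\label{apriori}
Under these assumptions:
\begin{itemize}
\item[(a)] $\|\nabla v\|_{L^r(B_R)}\le C(n,q,A,M,r,R)$ for all $r<+\infty$
and $R<1$;
\item[(b)] there is $K=K(n,q,A,M)$ such that, for every $\varepsilon>0$, the
set $\{|\nabla v|>K\}\cap B_{1/4}$ has measure at most $\varepsilon$
whenever $\|f\|_{L^4(B_1)}\le\varepsilon'$, where
$\varepsilon'=\varepsilon'(n,q,A,M,\varepsilon)>0$.
\end{itemize}
\end{Proposition}

This is proved in Sections~\ref{DuB} and~\ref{rays}. Here we derive the two
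theorems from it, with the help of three lemmas.

The change of unknown $(u(x_0+Rx)-s_0)/R$ preserves (\ref{gr}) and
(\ref{nab}), so we assume $B(x_0,R)=B_1$ and $|u|\le M$ there. Iterating
(\ref{nab}), we may replace $\omega$ by a power of it and suppose
$\omega^{p-1}\ge2$. Then, for a suitable $\Lambda_1\ge2\omega\Lambda$,
\begin{equation}\label{nab1}
G(\omega t)\ge2\omega G(t)-\Lambda_1\qquad(t\ge0)
\end{equation}
holds for $G=L(s,\cdot)$, for $\Lambda(1+t^q)$, and for $\Lambda+jt^p$ with
$j\ge1$. We set $L(s,t):=\Lambda(1+t^q)$ for $|s|>M$, which preserves the
minimality of $u$ on $B_1$. We shall often use that
\begin{equation}\label{null}
\nabla z=0\ \mbox{ a.e.\ on }z^{-1}(E)\qquad
\mbox{if } z\in W^{1,1}_{loc}\mbox{ and }E\subset\R\mbox{ is negligible}.
\end{equation}

The cost of remaining near a level is defined by a cell formula, in the
spirit of \cite{ABV}. Fix $K_0$ such that $L(s,t)>\Lambda+1$ for $t\ge K_0$.
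For an open interval $J$, let $\mu(J)$ be the infimum of the mean cost
$\frac1T\int_0^TL(y,|y'|)$ over all $T>0$ and all $K_0$-Lipschitz paths
$y\colon[0,T]\to J$. Put $\mu(s):=\sup_{J\ni s}\mu(J)$. This function is
lower semicontinuous, and $0\le\mu(s)\le L(s,0)$.

\begin{Lemma}\label{wait}
For all $J$ and $T,\varepsilon>0$ there is a closed $K_0$-Lipschitz path in
$J$ with duration $T$ and mean cost less than $\mu(J)+\varepsilon$. Moreover
$\mu(s)\le\iota(s):=\inf_tL(s,t)$ for a.e.\ $s$.
\end{Lemma}

\Pf{}
A path with mean cost less than $\mu(J)+\varepsilon$ contains, for $i$ large,
an arc of duration $T/(2i)$ with the same property. It is enough to run
through this arc back and forth $i$ times.

By the projection theorem and the Aumann--von Neumann selection theorem
\cite[Theorems III.22, III.23]{CaV}, $\iota$ is Lebesgue measurable, and for
$\varepsilon\in(0,1)$ there is a measurable $w\colon\R\to[0,K_0]$ with
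$L(s,w(s))\le\iota(s)+\varepsilon$. Let $\iota$ be approximately continuous
at $s_0\in J$. There are an interval $I\subset J$ and a set $E\subset I$,
with $|E|<\varepsilon|I|$, such that $L(s,w(s))\le\iota(s_0)+2\varepsilon$ on
$I\setminus E$. If $w$ vanishes somewhere on $I\setminus E$, a constant path
gives $\mu(J)\le\iota(s_0)+2\varepsilon$. Otherwise we enlarge $E$ slightly,
so that $\inf_{I\setminus E}w>0$, and set $w:=K_0$ on $E$. The path which
crosses $I$ with $y'=w(y)$ spends in $E$ at most a fraction $\varepsilon$ of
its time. Hence $\mu(J)\le\iota(s_0)+C\varepsilon$.
\EndPf

By (\ref{null}), neither ${\cal L}$ nor $\mu$ changes if we set
$L(s,t):=\Lambda(1+t^q)$ for $t>0$ and $s$ in a negligible Borel set. We may
thus assume that $\mu\le\iota$ everywhere, and that
$L^*(s,\sigma):=\sup_{t\ge0}(\sigma t-L(s,t))$ is a Borel function. Let
$\tilde L(s,0):=\mu(s)$ and $\tilde L(s,t):=L(s,t)$ for $t>0$. The convex
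envelope of $\tilde L(s,\cdot)$ is nondecreasing and is given by
$$L_0(s,t):=\sup_{\sigma\ge0}\big(\sigma t-\max\{L^*(s,\sigma),-\mu(s)\}\big).$$
It is locally Lipschitz in $t$, uniformly in $s$. Therefore a.e.\ $s$ is a
Lebesgue point of $L_0(\cdot,t)$ for all $t$ at once.

The next lemma adapts the convexification argument of \cite[Section~2]{DMF}.

\begin{Lemma}\label{cross}
For every $t>0$ there is $K_1\ge K_0$ with the following property. If $a<b$,
$T=(b-a)/t$, and $\varepsilon>0$, there is a $K_1$-Lipschitz path
$y\colon[0,T]\to[a,b]$ from $a$ to $b$ such that
$$\int_0^TL(y,|y'|)\le\frac1t\int_a^bL_0(s,t)\,ds+2\varepsilon T .$$
\end{Lemma}

\Pf{}
For each $s$ there are $0\le t_1\le t\le t_2$ and weights
$\lambda_1+\lambda_2=1$ with
$$\lambda_1t_1+\lambda_2t_2=t,\qquad
\lambda_1\tilde L(s,t_1)+\lambda_2\tilde L(s,t_2)<L_0(s,t)+\varepsilon .$$
We may require $t_2\le K_1$. Indeed, by (\ref{gr}) there is
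$K_1\ge K_0+t+1$, independent of $s$, such that for $\tau\ge K_1$ the value
$\tilde L(s,\tau)$ exceeds by at least $\tau$ a supporting line of
$L_0(s,\cdot)$ at $t$. If $t_2>K_1$ in an almost optimal combination, then
$\lambda_2t_2$, and hence $t-t_1$, is arbitrarily small. So $t_2$ can be
replaced by $K_1$, with new weights, at an arbitrarily small cost.

We select $t_i$ and $\lambda_i$ measurably in $s$. On $\{t_1=0\}$ let
$w:=t_2$. On each of the sets $\{2^{-j-1}t<t_1\le2^{-j}t\}$ the Lyapunov
theorem, applied with the weights $\lambda_it_i/t$, gives a measurable
choice $w(s)\in\{t_1(s),t_2(s)\}$ such that the integrals of $1/w$ and
$L(s,w)/w$ equal those of $1/t$ and $\sum_i\lambda_iL(s,t_i)/t$. The inverse
of $s\mapsto\int_a^s1/w$ is a $K_1$-Lipschitz path from $a$ to $b$, with cost
$\int_a^bL(s,w)/w\,ds$ and duration $T-T_0$, where
$T_0:=\frac1t\int_{\{t_1=0\}}\lambda_1ds$. If $T_0>0$, we insert in it a
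closed path in $J=(a,b)$ of duration $T_0$, given by Lemma~\ref{wait}. Since
$\mu(J)\le\mu(s)$ on $J$, the added cost is at most
$\frac1t\int_{\{t_1=0\}}\lambda_1\mu\,ds+\varepsilon T$.
\EndPf

\begin{Lemma}\label{relax}
If $v\in u+W^{1,1}_0(B_1)$ belongs to $W^{1,r}_{loc}(B_1)$ for all
$r<+\infty$, then ${\cal L}(u,B_1)\le\int_{B_1}L_0(v,|\nabla v|)\,dx$.
\end{Lemma}

\Pf{}
Assume that the right hand side is finite. Almost every $x_0$ is a point of
differentiability of $v$ and a Lebesgue point of $|\nabla v|^q$ and of
$L_0(v,|\nabla v|)$. Write $\nabla v(x_0)=te$ with $|e|=1$, $t\ge0$. By
(\ref{null}) we may also assume that $t=0$ or that $s_0:=v(x_0)$ is a Lebesgue
point of $L_0(\cdot,t)$. Let $D_r$ be a closed cube with center $x_0$, side
$2r$, and an edge parallel to $e$.

Fix $\vartheta\in(0,1)$. For small $r$ there is a Lipschitz function $y$ on
$[-r,r]$, with constant depending only on $t$ and on the data, such that
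$|y(\tau)-s_0-t\tau|\le\vartheta r$ and the mean cost of $y$ is at most
$L_0(s_0,t)+\vartheta$. For $t=0$ this is Lemma~\ref{wait}. For $t>0$ we apply
Lemma~\ref{cross} on the intervals of a fine partition of
$[s_0-tr,s_0+tr]$. We join $y(e\cdot(x-x_0))$ to $v$ by a cut-off function on
$D_r\setminus D_{(1-\vartheta)r}$. The gradient of the resulting function $z$
is bounded by $C+|\nabla v|$, so for small $r$ the layer costs at most
$C\vartheta|D_r|$, with $C$ independent of $\vartheta$ and $r$.

Thus, given $\varepsilon>0$, a.e.\ point is the center of arbitrarily small
cubes $D$ carrying a function $z\in v+W^{1,1}_0(D)$ with
${\cal L}(z,D)\le\int_D(L_0(v,|\nabla v|)+\varepsilon)$. By the Vitali theorem
countably many disjoint such cubes cover almost all of $B_1$. By (\ref{gr})
the series of the corresponding functions $z-v$ converges in
$W^{1,1}_0(B_1)$. We conclude by the minimality of $u$.
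\EndPf

\Pf{ of Theorem \ref{T2}}
For integers $j\ge\Lambda+3$ let $\mu_j(s):=\inf_{s'}(\mu(s')+j|s-s'|)$. Let
$G_j(s,\cdot)$ be the convex envelope of the function equal to $\mu_j(s)$ at
$0$ and to $\min\{L(s,t),\Lambda+jt^p\}$ for $t>0$. Then $G_j$ is Borel and
nondecreasing in $t$, it satisfies (\ref{gr}) and (\ref{nab1}), and
$G_j(s,0)=\mu_j(s)$. For $\sigma\ge0$ its conjugate decreases to
$\max\{L^*,-\mu\}$, so $G_j$ increases to $L_0$.

Let $\hat G_j$ be a mollification of $G_j$ in $s$. As its radius tends to
$0$, $\hat G_j(u,|\nabla u|)\to G_j(u,|\nabla u|)$ a.e. This follows from
(\ref{null}) where $\nabla u\neq0$, and from the continuity of $\mu_j$
elsewhere. By dominated convergence we can choose a radius less than $1/j$
such that $\int_{B_1}\hat G_j(u,|\nabla u|)\le{\cal L}(u,B_1)+1/j$. Define
$$F_j(s,|\xi|):=\int\!\!\!\int\hat G_j\big(s,(1+\tau)|\xi-\zeta|\big)
\varrho_\varepsilon(\tau)\varrho'_\varepsilon(\zeta)\,d\tau\,d\zeta
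+\varepsilon(1+|\xi|^2)^{p/2},$$
where $\varrho_\varepsilon,\varrho'_\varepsilon$ are radial mollifiers on $\R$
and $\R^n$. By convexity and (\ref{gr}), for a small
$\varepsilon=\varepsilon_j$ we have
$\hat G_j\le F_j\le(1+1/j)\hat G_j+1/j$.

In particular $F_j(s,t)\ge\frac32\omega F_j(s,t/\omega)-C$. By convexity
$F_j(s,t/\omega)\ge F_j-(1-1/\omega)\,t\partial_tF_j$. Together these give
$t\partial_tF_j\le(3\omega-2)(t\partial_tF_j-F_j)+2C$. In view of (\ref{gr}),
$F_j$ satisfies the hypotheses of Proposition~\ref{apriori} with
$A=A(p,q,\Lambda,\omega)$.

Take smooth functions $u_j\to u$ a.e.\ in $B_1$, with $|u_j|\le M$, and let
$v_j$ minimize
$$\int_{B_1}\Big(F_j(v,|\nabla v|)+\frac12(v-u_j)^2\Big)dx
\quad\mbox{on }u+W^{1,p}_0(B_1).$$
As $F_j$ does not depend on $s$ for $|s|\ge M+2$, truncation gives
$|v_j|\le M+2$. The function $F_j(s,|\xi|)$ is smooth. With constants depending
on $j$, its Hessian in $\xi$ is comparable to $(1+|\xi|)^{p-2}I$, its
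derivatives in $s$ are $O((1+|\xi|)^p)$, and those of $\nabla_\xi F_j$ are
$O((1+|\xi|)^{p-1})$. Under these natural conditions bounded weak solutions
of the Euler equation are smooth in the interior \cite[Chapter~4]{LU}. So
$v_j$ is a smooth solution of (\ref{EL}) with $f_j=v_j-u_j$.

A subsequence converges weakly in $W^{1,p}(B_1)$, and a.e., to a function
$v$. By Proposition~\ref{apriori}(a), Lemma~\ref{relax} applies to $v$. By the
Fubini theorem there are constants $|c_j|\le1/j$ such that, for $i\le j$,
$$\int_{B_1}F_j(v_j,|\nabla v_j|)\ge\int_{B_1}G_j(v_j+c_j,|\nabla v_j|)
\ge\int_{B_1}G_i(v_j+c_j,|\nabla v_j|).$$
By the theorem of De Giorgi, Buttazzo, and Dal Maso \cite{DBD},
$\int G(z,|\nabla z|)$ is lower semicontinuous on $W^{1,1}$ for the $L^1$
convergence if $G\ge0$ is Borel, convex and nondecreasing in $t$, and
$G(\cdot,0)$ is lower semicontinuous. We let $j\to\infty$ and then
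$i\to\infty$, and compare $v_j$ with $u$. This gives
$$\int_{B_1}L_0(v,|\nabla v|)+\frac12\int_{B_1}(v-u)^2\le{\cal L}(u,B_1).$$
By Lemma~\ref{relax} we have $v=u$, and so $f_j\to0$ in $L^4$. Now
Proposition~\ref{apriori} shows that $(|\nabla v_j|-K)^+\to0$ in
$L^1(B_{1/4})$. Hence $|\nabla u|\le K$ a.e.\ in $B_{1/4}$.
\EndPf

\Pf{ of Theorem \ref{T1}}
Locally $u$ is a quasi-minimum of $\int(1+|\nabla u|^p)$, so it is locally
bounded \cite{GG}. Let $\lambda:=1+R^{-1}\osc_{B(x_0,R)}u$. Then $u/\lambda$
is a local minimizer for $\lambda^{-p}L(\lambda s,\lambda t)$, which satisfies
(\ref{gr}) with the same constants. We apply Theorem~\ref{T2} with $M=1$.
\EndPf

\section{DuBois-Reymond Inequalities}\label{DuB}

Let $F$, $v$, $f$ be as in Proposition~\ref{apriori}. For $E\ge A$ let
$w_E(s)$ be the solution $t$ of $P(s,t)=E$, and let
$\sigma_E(s):=F_t(s,w_E(s))$. We have $E\le w_E\sigma_E\le AE$ and
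$\partial_E\sigma_E=1/w_E\le\sigma_E/E$. Therefore
\begin{equation}\label{ratio}
1\le\sigma_{E'}/\sigma_E\le E'/E\quad\&\quad 1\le w_{E'}/w_E\le AE'/E
\qquad(A\le E\le E').
\end{equation}
On $\{\nabla v\ne0\}$ we put
$$w:=|\nabla v|,\quad\nu:=\nabla v/w,\quad H:=\dv\nu,\quad
\Pi:=I-\nu\otimes\nu,\quad\partial_\nu:=\nu\cdot\nabla .$$
We regard $P$, $\sigma:=F_t$, $m:=w\sigma$, and $\hat f:=f/\sigma$ as functions
of $x$, and set $P:=0$ where $\nabla v=0$. All computations take place near
$\{P\ge A\}$, where $w\ge1/A$ and $|\hat f|\le A|f|$. Since
$\partial_\nu P=w(\partial_\nu\sigma-F_s)$, equation (\ref{EL}) becomes
\begin{equation}\label{DBR}
\partial_\nu P=-m(H-\hat f).
\end{equation}
For $n=1$ and $f=0$ this is the DuBois-Reymond condition. From
$D\nu=\Pi D^2v/w$ we obtain the identities
\begin{eqnarray}
&\partial_\nu\nu=\Pi\nabla w/w,\qquad\dv(w\Pi)=-wH\nu,\label{id1}\\
&\dv(\partial_\nu\nu-H\nu)=\tr\big((D\nu)^2\big)-H^2\ge-H^2 .\label{id2}
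\end{eqnarray}

Let $C_0:=11A^2$. A {\em profile\/} is a pair of functions $(\Phi,h)$ on an
open interval of levels, with $\Phi\ge A$, such that
\begin{equation}\label{prof}
\Phi'=h\,\sigma_\Phi,\qquad h'=-C_0h^2/w_\Phi .
\end{equation}
Here $w_\Phi(s):=w_{\Phi(s)}(s)$, and likewise for $\sigma_\Phi$. Constants,
with $h=0$, are profiles. Functions of $s$ are always evaluated at $v(x)$. We
set
$$Q:=(P-\Phi)^+,\qquad X:=|\partial_\nu Q|+Q|H| .$$

\begin{Lemma}\label{cacc}
Let $\eta\ge0$ be Lipschitz with compact support in $B_1$, and let $\Gamma$ be
a continuous function with $|\nabla\eta|^2\le\Gamma$ a.e.\ and
$D^2(\eta^2)\le\Gamma I$ in the sense of distributions. Let $(\Phi,h)$ be a
profile defined on $v({\rm supp}\,\eta)$, and let $\ell\ge1$, with $h=0$ if
$\ell>1$. Then
$$\int\eta^2P^{\ell-1}X^2\le C\int\Big(Q^2P^{\ell-1}|\partial_\nu\eta|^2
+\Gamma QP^\ell\min\Big\{1,\frac{w}{w_\Phi}-1\Big\}
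+\eta^2P^{\ell+1}\hat f^2\Big),$$
where $C=C(n,A,\ell)$ and the integrals are over $\{Q>0\}\cap{\rm supp}\,\eta$.
\end{Lemma}

\Pf{}
Let $\hat H:=H+h$ and $\phi:=QP^\ell$. On $\{Q>0\}$ we have $w\ge w_\Phi$, so
(\ref{id2}) and (\ref{prof}) give
$\dv(\partial_\nu\nu-\hat H\nu)\ge C_0h^2-H\hat H$. Multiplying by
$\phi\eta^2$ we get
\begin{equation}\label{test}
\int\eta^2\big(C_0\phi h^2-\phi H\hat H-\hat H\partial_\nu\phi\big)
\le\int\phi\hat H\partial_\nu\eta^2-\int\frac{\Pi\nabla w}{w}\cdot\nabla(\phi\eta^2).
\end{equation}

Consider the last term. Here $\phi=\phi(v,w)$, with $\phi(s,t)$ nondecreasing
in $t$. As $\Pi\nabla v=0$, we have $\Pi\nabla w\cdot\nabla\phi\ge0$. Let
$$b:=w\int_0^w\phi(v,\tau)\,\tau^{-2}d\tau ,$$
so that $w\,\Pi\nabla(b/w)=\phi\,\Pi\nabla w/w$. For smooth $\zeta$ with
compact support, (\ref{id1}) yields
$$-\int\phi\,\frac{\Pi\nabla w}{w}\cdot\nabla\zeta
=\int b\,\big(\tr(\Pi D^2\zeta)-H\partial_\nu\zeta\big).$$
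Taking for $\zeta$ the mollifications of $\eta^2$, we see that the last term in
(\ref{test}), with its sign, is at most
$\int b\,(n\Gamma-H\partial_\nu\eta^2)$. For $\tau\le w$ we have
$\phi(v,\tau)\le\phi\,(P(v,\tau)/P)^2$, and $\phi(v,\tau)=0$ for
$\tau\le w_\Phi$. By (\ref{ratio}), $P(v,\tau)/P\le A\tau/w$ in the remaining
range. Hence
\begin{equation}\label{b}
0\le b\le\phi\,\min\{A^2,\,w/w_\Phi-1\}.
\end{equation}

We turn to the left hand side. By (\ref{DBR}) and (\ref{ratio}), on $\{Q>0\}$
\begin{equation}\label{dQ}
\partial_\nu Q=-m(\hat H-\hat f)+mh\,(1-\sigma_\Phi/\sigma),\qquad
0\le1-\sigma_\Phi/\sigma\le Q/P .
\end{equation}
Therefore $|\partial_\nu\phi+J(\hat H-\hat f)|\le2A\phi|h|$, where
$J:=m(P^\ell+\ell QP^{\ell-1})$ satisfies
$P^{\ell+1}+\phi\le J\le CP^{\ell+1}$. Since $\phi\le P^{\ell+1}$, the bracket
in (\ref{test}) is at least
$$P^{\ell+1}\hat H^2+C_0\phi h^2-3A\phi|h\hat H|-J|\hat H\hat f|
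\ge\tfrac12P^{\ell+1}\hat H^2+2A^2\phi h^2-CP^{\ell+1}\hat f^2 .$$
By (\ref{b}) the terms containing $\partial_\nu\eta^2$ are bounded by
$$2\eta|\partial_\nu\eta|\big((\phi+b)|\hat H|+b|h|\big)\le
\eta^2\big(\tfrac14P^{\ell+1}\hat H^2+A^2\phi h^2\big)
+CQ^2P^{\ell-1}|\partial_\nu\eta|^2+b\Gamma .$$
We have thus estimated $\int\eta^2(P^{\ell+1}\hat H^2+\phi h^2)$. To conclude,
observe that $X\le C(P|\hat H|+P|\hat f|+Q|h|)$ by (\ref{dQ}).
\EndPf

\begin{Lemma}\label{mom}
For $r<+\infty$ and $R<1$ we have $\int_{B_R}(P^+)^r\le C(n,q,A,M,r,R)$.
\end{Lemma}

\Pf{}
Take $\Phi=A$ and $\eta=\eta_0^j$, where $\eta_0$ is a smooth cut-off function
equal to $1$ on $B_R$ and $j\ge2$. We can choose $\Gamma=C\eta_0^{2j-2}$. Since
$w=\partial_\nu v$, an integration by parts and Lemma~\ref{cacc} give
$$\int\eta^2Q^2P^{\ell-1}w\le M\int|\dv(\eta^2Q^2P^{\ell-1}\nu)|
\le C\int_{\{P>A\}}\eta_0^{2j-2}P^{\ell+1}.$$
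By (\ref{S}) the left hand side controls
$\int_{\{P>2A\}}\eta_0^{2j}P^{\ell+1+1/q}$. For $j$ large the right hand side
is absorbed by the Young inequality. As $\ell$ is arbitrary, the lemma
follows.
\EndPf

By (\ref{S}) this proves Proposition~\ref{apriori}(a).

From now on we divide $F$ and $f$ by a large number $\lambda\ge A$, to be
chosen at the end. This does not change $\hat f$. By homogeneity
(\ref{ratio}) and Lemma~\ref{cacc} now hold for $E\ge1$ and $\Phi\ge1$, and
Lemma~\ref{mom} holds uniformly in $\lambda$. For $k\in[1,2]$ let
$$\psi_k(s):=\int_0^s\frac{ds'}{w_k(s')},\qquad g_k:=\psi_k(v).$$
Then $\partial_\nu g_k=|\nabla g_k|=w/w_k$. This lies between $1$ and $AP$ on
$\{P>k\}$, and $|\nabla g_k|\le1$ elsewhere. By (\ref{ratio})
\begin{equation}\label{psi}
\psi_k'\le\psi_{k'}'\le2A\psi_k'\qquad(1\le k'\le k\le2).
\end{equation}
By (\ref{S}), for $\lambda$ large we have $|g_k|\le1/100$.

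Let $\gamma=\gamma(n,A)\in(0,\frac12)$ be the constant fixed in the proof of
Lemma~\ref{tube}, and put
$$c:=\frac{\gamma}{32n},\quad\kappa:=\frac c4,\quad N:=\frac{12n}{\kappa},\quad
\beta:=\frac\kappa8,\quad\theta:=\frac{\beta}{C_0+3}.$$
Below, $C$ and $\bar\delta$ depend only on $n,q,A,M$, and not on $\lambda$. The
number $\bar\delta$ is as small as the argument requires. We consider scales
$\delta$ such that
\begin{equation}\label{delta}
0<\delta\le\bar\delta\quad\&\quad\|\hat f\|_{L^4(\{P>1\})}\le\delta^N,
\end{equation}
and we set $a:=\delta^{N(1-2\kappa)}$ and $\tau:=a^{1/(16n)}\le\delta^{20}$. The
open $\delta$-neighborhood of a set $E$ is denoted by $N_\delta(E)$. In the
next two lemmas $k\in[1,2]$, $g:=g_k$, and $U$ is an open convex set with
\begin{equation}\label{small}
N_\delta(U)\subset B_{3/4}\quad\&\quad|\{P>k\}\cap N_\delta(U)|\le a .
\end{equation}

\begin{Lemma}\label{lip}
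We have $|g(x)-g(y)|\le|x-y|+C\tau^8$ for all $x,y\in\overline U$.
\end{Lemma}

\Pf{}
Let $\varepsilon:=\tau^8$ and $z:=(|\nabla g|-1)^+$. By (\ref{small}) and
Lemma~\ref{mom}, the integral of $z+z^{2n}$ on $N_\delta(U)$ is at most
$Ca^{1/2}=C\varepsilon^n$. By the Morrey inequality $g(x)$ differs from the
mean of $g$ on $B(x,\varepsilon)$ by at most $C\varepsilon$. Integrating along
parallel segments, we see that the means on $B(x,\varepsilon)$ and
$B(y,\varepsilon)$ differ by at most $|x-y|+C\varepsilon^{1-n}\int z$.
\EndPf

\begin{Lemma}\label{tube}
Let $V$ be open, with $B(x_0,\delta^{11})\subset V$ and
$N_{2\delta}(V)\subset U$. Let $(\Phi,h)$ be a profile defined on
$v(\overline{N_\delta(V)})$, with $\Phi\ge k$. Suppose that each
$y\in N_\delta(V)\setminus V$ satisfies
\begin{equation}\label{alt}
\Phi(v(y))\ge\delta^{-\theta}\quad\mbox{or}\quad
|g(y)-g(x_0)|\le|y-x_0|-\delta^{10}.
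\end{equation}
Then $\int_{B(x_0,\delta^{11})}Q^2\le\delta^{N+1}$.
\end{Lemma}

\Pf{}
Let $\eta_0$ and $\eta_1$ be smooth cut-off functions, equal to $1$ on $V$ and
on $N_\delta(V)$, and supported in $N_\delta(V)$ and in $N_{2\delta}(V)$, with
$|D^j\eta_i|\le C\delta^{-j}$ for $j=1,2$. By (\ref{small}) and Lemma~\ref{mom}
we have $\int_{U\cap\{P>k\}}P^2\le Ca^{1-c}$. Lemma~\ref{cacc} with $\ell=1$,
applied to $\Phi$ and to the constant $k$, gives
\begin{equation}\label{crude}
\int|\dv(\eta_0^2Q^2\nu)|+\int|\dv(\eta_1^2(P-k)^+P\nu)|\le C{\cal E},\qquad
{\cal E}:=\delta^{-2}a^{1-c}.
\end{equation}

{\em Comparison functions.} The function
$\hat g(x):=\min\{1,\inf_{y\in U}(g(y)+|x-y|)\}$ is $1$-Lipschitz on $\R^n$,
and $|g-\hat g|\le C\tau^8$ on $U$ by Lemma~\ref{lip}. On $\{P>k\}$ we have
$0\le|\nabla g|-1\le\partial_\nu(g-\hat g)$. Integrating by parts and using
(\ref{crude}) we find
\begin{equation}\label{Z}
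\int_{{\rm supp}\,\eta_0}QP\,(w/w_\Phi-1)\le
\int\eta_1^2(P-k)^+P\,\partial_\nu(g-\hat g)\le C\tau^8{\cal E}.
\end{equation}
Let $\tilde g$ be a mollification of $\hat g$ with radius $\tau^5$. It is
$1$-Lipschitz, $|\tilde g|\le1$, $|D^2\tilde g|\le C\tau^{-5}$, and
$|g-\tilde g|\le2\tau^5$ on $U$. Define
$$G_+(x):=\max_y\big(\tilde g(y)-(1-\tau^3)|x-y|\big),\quad
G_-(x):=\min_y\big(\tilde g(y)+(1-\tau^3)|x-y|\big).$$
These functions are $(1-\tau^3)$-Lipschitz. If $y_\pm$ are optimal for $x$,
then $0\le\pm(G_\pm-\tilde g)(x)\le\tau^3|y_\pm-x|\le3\tau^3$. Put
$$Z:=3-\partial_\nu(\tilde g+G_++G_-)\ge\tau^3 .$$
On $\{Q>0\}$ we have $Z\le\partial_\nu(3g-\tilde g-G_+-G_-)$, so by
(\ref{crude})
\begin{equation}\label{noise}
\int\eta_0^2Q^2Z\le C\tau^3{\cal E}.
\end{equation}

{\em A Hardy inequality.} Let $R_\pm:=\tau\pm(G_\pm-g)/\tau^3$ and
$R:=\min\{R_+,R_-\}$. On $U$ we have
$\tau/2\le R_\pm\le|y_\pm-x|+3\tau/2\le4$, and on $\{Q>0\}$ we have
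$\pm\partial_\nu(1/R_\pm)\ge1/R_\pm^2$. For Lipschitz $\eta\ge0$ supported in
${\rm supp}\,\eta_0$ it follows that
$$\int\frac{\eta^2Q^2}{R_\pm^2}\le\int\frac{|\dv(\eta^2Q^2\nu)|}{R_\pm}
\le2\int\frac{\eta Q}{R_\pm}\,(\eta X+Q|\partial_\nu\eta|),$$
whence
\begin{equation}\label{hardy}
\int\eta^2Q^2R^{-2}\le16\int(\eta^2X^2+Q^2|\partial_\nu\eta|^2).
\end{equation}

{\em The weight.} Let $S$ be the closure of the set of points of
$N_\delta(V)\setminus V$ which satisfy the second condition in (\ref{alt}).
Define
$$\pi(x,y):=|x-y|^2-(\tilde g(x)-\tilde g(y))^2\ge0,\qquad
d(x):=\min\{1,\inf_{y\in S}\pi(x,y)\}.$$
On $B_1$ we have $|\nabla d|\le C$ and $D^2d\le C\tau^{-5}I$. Moreover $d=0$ on
$S$, and $d\ge\delta^{20}/4$ on $B(x_0,\delta^{11})$. We claim that, with an
absolute constant $C_1$,
\begin{equation}\label{dd}
|\partial_\nu d|\le C_1\big((d+\tau)/R+\sqrt Z\big)
\quad\mbox{a.e.\ on }U\cap\{P>k\}.
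\end{equation}
This is clear where $R<2\tau$ or $d=1$. Let $x$ be another point, at which $d$
and $G_\pm$ are differentiable. Let $y\in S$ be optimal for $d(x)$, and put
$\Delta:=\tilde g(x)-\tilde g(y)$ and $T:=(x-y)\cdot\nu-\Delta$. Then
$$\partial_\nu d=2T+2\Delta(1-\partial_\nu\tilde g)=2T+O(Z).$$
Write $y_\pm=x\pm r_\pm e_\pm$, with $|e_\pm|=1$ and $r_\pm\ge R/4$. We have
$\nabla G_\pm(x)=(1-\tau^3)e_\pm$, so $|\nu-e_\pm|^2\le4Z$. Also
$\tilde g(y_\pm)=\tilde g(x)\pm r_\pm(1+O(\tau^3))$. Expanding the squares we get
$$0\le\pi(y_\pm,y)=d(x)\pm2r_\pm T+O(r_\pm\sqrt Z).$$
Using both signs we obtain $|T|\le2d/R+O(\sqrt Z)$, which proves (\ref{dd}).

{\em Conclusion.} Take $\eta:=\eta_0\,(d+\tau)^\gamma$. In Lemma~\ref{cacc} we
can choose $\Gamma=C\tau^{-6}$, and by (\ref{dd})
$$|\partial_\nu\eta|^2\le4C_1^2\gamma^2\eta^2R^{-2}+C\eta_0^2\tau^{-2}Z
+2(d+\tau)^{2\gamma}|\nabla\eta_0|^2 .$$
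We combine (\ref{hardy}) with Lemma~\ref{cacc}, and fix $\gamma=\gamma(n,A)$ so
small that the contribution of the first term is absorbed. By (\ref{noise})
the second term contributes $C\tau{\cal E}$. Where $\nabla\eta_0\ne0$ and $Q>0$
we have $d=0$ or $P>\delta^{-\theta}$. By Lemma~\ref{mom} with a large exponent,
the third term therefore contributes $C\tau^{2\gamma}{\cal E}+a^2$. The term
with $\Gamma$ is at most $C\tau^2{\cal E}$ by (\ref{Z}), and the term with
$\hat f$ is at most $Ca^2$ by (\ref{delta}). Since $\tau^{2\gamma}=a^{4c}$,
$$\int_{B(x_0,\delta^{11})}Q^2\le C\delta^{-20}\int\eta^2Q^2R^{-2}
\le C\delta^{-22}a^{1+3c}\le C\delta^{N+2Nc-22}.$$
As $2Nc=96n$, the lemma is proved.
\EndPf

\section{Propagation Along Rays}\label{rays}

We keep the notation of the previous section. We say that a point $x$ is
{\em $(k,\delta)$-heavy\/} if $|\{P>k\}\cap B(x,\delta^{11})|\ge\delta^N$.

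\begin{Lemma}\label{step}
Let $\delta$ satisfy (\ref{delta}), let $k\in[1,2]$ and $g:=g_k$, and let
$x\in B_{1/2}$ be $(k+\delta^\theta,\delta)$-heavy. Then there exist $s\in\R$, a
unit vector $e$, and a $(k,\delta^{1-\kappa})$-heavy point $x'$ with
$|x'-x-se|\le4\delta^{1-\beta}$. Moreover, if $s\ne0$,
\begin{eqnarray}
&|g(x+te)-g(x)-t|\le\delta\quad\mbox{for $t$ between $0$ and $s$},\label{ray}\\
&|g(y)-g(x)-e\cdot(y-x)|\le2|y-x|^2/\delta+10\delta^{10}
\quad\mbox{for }y\in B(x,\delta).\label{flat}
\end{eqnarray}
\end{Lemma}

\Pf{}
In this proof ``heavy'' means $(k,\delta^{1-\kappa})$-heavy. If a subset of
$B_{3/4}$ has no heavy point, a covering argument shows that it meets
$\{P>k\}$ in measure at most $C\delta^{N(1-\kappa)-11n}\le a$. By the
hypothesis on $x$, the conclusion of Lemma~\ref{tube} is false at $x_0=x$
whenever $\Phi\le k+\delta^\theta/2$ on $B(x,\delta^{11})$.

Let $\rho:=\delta^{1-\beta}$. If $B(x,4\rho)$ contains a heavy point we take
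$s=0$. Otherwise $U:=B(x,3\rho)$ satisfies (\ref{small}). We claim that there
are $y_\pm\in U$ with
\begin{equation}\label{two}
\pm(g(y_\pm)-g(x))\ge\max\{\delta,\,|y_\pm-x|-\delta^{10}\}.
\end{equation}
Changing the sign of $v$, it is enough to find $y_-$. Suppose that it does
not exist, and let $V:=\{y\in B(x,2\rho)\;|\;g(y)>g(x)-\delta\}$. By
Lemma~\ref{lip}, $V$ contains $B(x,\delta^{11})$, and $g>g(x)-3\delta$ on
$\overline{N_\delta(V)}$. Define $s_0$ by $\psi_k(s_0)=g(x)-3\delta$, and solve
(\ref{prof}) on $[s_0,+\infty)$ with $\Phi(s_0)=k$ and
$h(s_0)=h_0:=\delta^{\theta-1}/(32A)$. The solution is global by (\ref{ratio}).
In the variable $\xi:=\int_{s_0}^{\,\cdot}1/w_\Phi$ we have
$$h=\frac{h_0}{1+C_0h_0\xi},\qquad h\le\frac{d\log\Phi}{d\xi}\le Ah,\qquad
1\le\frac{d\psi_k}{d\xi}\le A\Phi .$$
On $B(x,\delta^{11})$ this gives $\xi\le4\delta$ and
$\Phi\le k+\delta^\theta/2$. As long as $\Phi\le\delta^{-\theta}$ it gives
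$\xi\le\delta^{-C_0\theta}/h_0$, and so
$$\psi_k-\psi_k(s_0)\le32A^2\delta^{1-(C_0+2)\theta}\le\rho .$$
Thus the first condition in (\ref{alt}) holds where $g\ge g(x)+\rho$. At any
other point $y\in N_\delta(V)\setminus V$, either $g(y)\le g(x)-\delta$, or else
$|y-x|\ge2\rho$ and $|g(y)-g(x)|\le\rho$. In both cases the second condition
holds. Lemma~\ref{tube} gives a contradiction, and (\ref{two}) is proved.

By Lemma~\ref{lip} we have $|y_\pm-x|\ge\delta/2$. Let
$e_\pm:=\pm(y_\pm-x)/|y_\pm-x|$. Comparing $g(y)$ with $g(y_\pm)$ by the same
lemma, we obtain for $y\in U$
$$e_+\cdot(y-x)-\frac{|y-x|^2}{\delta}-2\delta^{10}\le g(y)-g(x)\le
e_-\cdot(y-x)+\frac{|y-x|^2}{\delta}+2\delta^{10}.$$
The choice $y=x+\delta(e_+-e_-)/4$ shows that $|e_+-e_-|^2\le32\delta^9$, and
(\ref{flat}) follows with $e:=e_+$.

Let $s_-<0<s_+$ be the values of $t$ nearest to $0$ at which
$|g(x+te)-g(x)-t|=\delta$. They exist, and $|s_\pm|\le1/50+\delta$. Let $I$ be
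the segment from $x+s_-e$ to $x+s_+e$. It is enough to find a heavy point in
$N_{4\delta}(I)$. If there is none, then $U:=N_{3\delta}(I)$ satisfies
(\ref{small}). Take $V:=N_\delta(I)$ and $\Phi:=k$. Since the conclusion of
Lemma~\ref{tube} is false, some $y\in U\setminus V$ satisfies
$|g(y)-g(x)|>|y-x|-\delta^{10}$.

By symmetry we assume $g(y)>g(x)$. Write $y=x+re'$, with $|e'|=1$ and
$\delta\le r\le1$. Lemma~\ref{lip} gives
$$|g(x+te')-g(x)-t|\le2\delta^{10}\qquad(0\le t\le r).$$
Comparing with (\ref{flat}) at $t=\delta^5$ we get $|e-e'|\le3\delta^2$. If
$r\le s_+$, this implies $y\in V$. If $r>s_+$, it implies
$|g(x+s_+e)-g(x)-s_+|\le4\delta^2$. Both are impossible.
\EndPf

We now iterate. Let $\delta_0$ satisfy (\ref{delta}), let $x_0\in B_{1/4}$ be
$(2,\delta_0)$-heavy, and put
$$k_0:=2,\qquad k_{i+1}:=k_i-\delta_i^\theta,\qquad
\delta_{i+1}:=\delta_i^{1-\kappa}.$$
While $\delta_i\le\bar\delta$, the ratios $\delta_i/\delta_{i+1}\le
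\bar\delta^\kappa$ are as small as we please. So a sum of a fixed power of the
$\delta_j$ is at most twice its last term, and $k_{i+1}\ge1$. As long as
$\delta_i\le\bar\delta$ and $x_i\in B_{1/2}$, Lemma~\ref{step} provides $s_i$,
$e_i$, and a $(k_{i+1},\delta_{i+1})$-heavy point $x_{i+1}$. If $s_i=0$ and
$i\ge1$, we choose $e_i:=e_{i-1}$. The number of steps is unbounded as
$\delta_0\to0$, and each $|s_i|$ may be of order $1/100$.

\begin{Lemma}\label{chain}
All points $x_i$ obtained in this way belong to $B_{1/2}$.
\end{Lemma}

\Pf{}
Consider the path which runs along the segment from $x_j$ to $x_j+s_je_j$,
jumps to $x_{j+1}$, and so on. To the point $x_j+te_j$ of this path we assign
the abscissa $\chi:=s_0+\dots+s_{j-1}+t$, which does not change at the jumps.
Put
$$r_j:=\delta_j^{1-3\beta},\qquad\alpha_j:=\delta_j^{\kappa/10},\qquad
d_j:=\delta_j^{1+\kappa/4},$$
and note that $r_{j-1}\le\delta_j^{\kappa/4}d_j$. By Lemma~\ref{mom} the
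functions $g_k$ are uniformly H\"older continuous on $B_{3/4}$ with exponent
$1-\beta$. Hence the $j$-th jump changes the position, and each $g_k$, by at
most $r_j$.

We cut the path into {\em blocks\/} at the points $x_i$ where
$|e_i-e_{i-1}|>\alpha_i$. Consider a block whose last segment has index $l$.
Let $y$ and $y'$ be two of its points, in this order, and let
$D:=\chi(y')-\chi(y)$. Summation by parts gives
\begin{equation}\label{abel}
y'-y=De_l-\sum_j\chi_j\,(e_{j+1}-e_j)+O(r_l),
\end{equation}
where each $\chi_j$ is a value taken by $\chi-\chi(y)$ between $y$ and $y'$. So
the diameter of the block is at most $2\osc\chi+Cr_l$.

Suppose now that $0\le\chi-\chi(y)\le2D$ between $y$ and $y'$. We claim that
\begin{eqnarray}
&|y'-y-De_l|\le C(\alpha_lD+r_l),\qquad|y'-y|\le D+C(\alpha_l^2D+r_l),
\label{c1}\\
&g_k(y')-g_k(y)\ge D-Cr_l\qquad(1\le k\le k_{l+1}).\label{c2}
\end{eqnarray}
Both inequalities in (\ref{c1}) follow from (\ref{abel}), because
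$$|(e_{j+1}-e_j)\cdot e_l|
=\big|(e_{j+1}-e_j)\cdot\big(e_l-\tfrac12(e_j+e_{j+1})\big)\big|
\le2\alpha_{j+1}\alpha_l .$$
For (\ref{c2}) we follow along the path the quantity
$\Delta:=(\chi-\chi(y))-(g-g(y))$, where $g=g_{k_{j+1}}$ during the $j$-th
segment and jump. By (\ref{ray}), this step increases $\Delta$ by at most
$3r_j$. When the index of $g$ is lowered we use (\ref{psi}). If $v\ge v(y)$ at
the current point, $\Delta$ does not increase. If $v<v(y)$, then $\Delta$ is a
sum of two nonnegative terms, and is multiplied by at most $2A$. Since
$r_j\le r_{j+1}/(4A)$, we obtain $\Delta\le Cr_l$, which is (\ref{c2}). The
symmetric statements hold if $2D\le\chi-\chi(y)\le0$.

Taking for $y$ and $y'$ the points where $\chi$ is extremal, we deduce from
(\ref{c2}) that $\osc\chi\le1/50+Cr_l$ on every block.

Next consider a block which ends at a cut point $x_i$. Then $s_i\neq0$, so
(\ref{flat}) holds at $x_i$. We show that $|\chi-\chi(x_i)|<d_i$ on this block.
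If not, let $y$ be the last point of the block with
$|\chi(y)-\chi(x_i)|=d_i$. By symmetry we assume $\chi(y)<\chi(x_i)$. Then
(\ref{c1}) and (\ref{c2}) hold with $y'=x_i$, $D=d_i$, and $l=i-1$. From
(\ref{c2}) and (\ref{flat}) we get
$$e_i\cdot(x_i-y)\ge d_i\,(1-C\delta_i^{\kappa/4}).$$
By the second inequality in (\ref{c1}),
$|x_i-y-d_ie_i|^2\le Cd_i^2(\alpha_{i-1}^2+\delta_i^{\kappa/4})$. By the first
one,
$$|e_i-e_{i-1}|\le C(\alpha_{i-1}+\delta_i^{\kappa/8})\le\alpha_i ,$$
so $x_i$ is not a cut point. This is a contradiction.

Thus a block ending at a cut point $x_i$ has diameter at most $Cd_i$, and the
last block has diameter at most $1/25+C\bar\delta^{1/2}$. At every stage the
path therefore stays within a distance $1/25+C\bar\delta^{1/2}<1/4$ from $x_0$.
\EndPf

\Pf{ of Proposition \ref{apriori}(b)}
Since $\bar\delta$ does not depend on $\lambda$, Lemma~\ref{mom}, applied
before the normalization, allows us to fix $\lambda=\lambda(n,q,A,M)$ so that
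\begin{equation}\label{init}
|\{P>1\}\cap B_{3/4}|<\bar\delta^N .
\end{equation}
Let $\delta_0\le\bar\delta$ and $\varepsilon':=\delta_0^N/A$, so that
(\ref{delta}) holds for $\delta_0$. Suppose that $B_{1/4}$ contains a
$(2,\delta_0)$-heavy point. By Lemma~\ref{chain} the iteration continues up to
the first index $i$ with $\delta_i>\bar\delta$. Then $x_i\in B_{1/2}$ is
$(k_i,\delta_i)$-heavy, with $k_i\ge1$, and this contradicts (\ref{init}).

Hence there is no such point, and
$|\{P>2\}\cap B_{1/4}|\le C\delta_0^{N-11n}$, which is less than $\varepsilon$
for $\delta_0$ small. By (\ref{S}), where $P\le2$ we have
$|\nabla v|\le K:=2A\lambda$.
\EndPf

\end{document}
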